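# The limit of the inverse Monge–Ampère flow and the optimal Ding destabilizer of a Fano manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^2$-optimal Ding destabilizer of any Fano variety is the truncation of a unique valuation, whose graded ring is finitely generated. We then prove an analogue of the Hamilton–Tian conjecture, in the topology of currents. On any Fano manifold, every sequence of Kähler metrics minimizing the Ding energy converges to a singular Mabuchi soliton on a Fano variety. In particular, so does the inverse Monge–Ampère flow. The limit depends only on the manifold and arises from a two-step degeneration.

## 1. Introduction

Let $X$ be a Fano manifold of dimension $n$, and let $h$ be the normalized Ricci potential of a Kähler metric $\omega\in2\pi c_1(X)$. Put
$$\mathcal E(\omega)=\frac{\int e^{2h}\omega^n}{\int\omega^n}=1+\frac{\int(1-e^h)^2\omega^n}{\int\omega^n}.$$
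Up to the constant $1$, this is the Ding (or Ricci–Calabi) energy. Its critical points are the Mabuchi solitons, and it decreases along the inverse Monge–Ampère flow $\dot\phi=1-e^h$.

For toric $X$, Yao [Y] proved a moment–weight equality for $\inf\mathcal E$. He showed that the optimal destabilizer is the positive part of an affine function, possibly of irrational slope, and he solved the soliton equation on the part of the polytope where this function is positive. He asked whether the flow converges to a singular Mabuchi soliton on a Fano variety, as in the Hamilton–Tian conjecture.

**Previous results.**

- The flow exists for all time [CHT]. Hisamoto [H] proved the moment–weight equality for all Fano manifolds and showed that the flow minimizes $\mathcal E$.
- An optimal destabilizer exists as a finite-energy geodesic ray [Xia, H]. Whether it has an algebraic description is asked in [H].
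- The convergence results known to me require a canonical metric on $X$, or on a nearby smooth manifold. See [CHT] and the recent work [CDL, Kl, Y2, As] on the flow.
- Uniform relative Ding stability implies the existence of a Mabuchi soliton [HL1].
- For the Kähler–Ricci flow, the limit and its algebraic description are known [Ba, CW, CSW, HL2, BLXZ]. Wang [W] extended the algebraic theory to other strictly positive weights.

The present problem differs from the Kähler–Ricci case in two ways. The weight can vanish on an open set, and volume is then lost in the limit.

**Results.** A *Fano variety* is a complex projective klt variety with $-K$ ample. Write $R=\bigoplus R_m$ for its anticanonical ring, $A(v)$ for the log discrepancy of a valuation, and $\mathrm{DH}$ for Duistermaat–Heckman measures. For a filtration $F$, write $\mathbf D(F)$ for its Ding invariant and $\|F\|$ for its $L^2$-norm (see §2).

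**Theorem A.** *Let $X$ be a Fano variety.*

1. *The function*
$$q(v,c)=2(A(v)-c)+\int(c-\lambda)_+^2\,d\mathrm{DH}_v(\lambda)$$
*has a unique minimizer $(v,c)$. The minimum is $-\Lambda(X)$, where $\Lambda(X)=c-A(v)\ge1$.*
2. *The valuation $v$ is quasi-monomial, $\mathrm{gr}_vR$ is finitely generated, and $X_0=\operatorname{Proj}\mathrm{gr}_vR$ is a Fano variety.*
3. *Every filtration satisfies $-\mathbf D(F)\le\sqrt{\Lambda(X)-1}\,\|F\|$. If $\Lambda(X)=1$, then $v$ is trivial. If $\Lambda(X)>1$, equality holds for the truncation $R_m\ni s\mapsto\min(v(s),cm)$. Up to scaling, translation and equivalence, this is the only filtration of positive norm giving equality.*

A psh metric $\phi$ on $-K_Y$, for $Y$ a Fano variety, defines a measure $\mu_\phi=e^{-\phi}$. Let $\mathcal P(Y)$ be the set of those $\phi$ for which $\mu_\phi$ has mass one. Let $\mathrm{MA}(\phi)$ be the non-pluripolar Monge–Ampère measure, normalized to have mass one for bounded $\phi$.

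**Definition.** A *singular Mabuchi soliton* on $Y$ consists of $\phi\in\mathcal P(Y)$ and a holomorphic vector field $\xi$, with complex flow $\gamma_\tau$, such that $\gamma_{is}^*\phi=\phi$ for $s\in\mathbb R$ and the Hamiltonian $\theta=\frac d{dt}\big|_{0^+}\gamma_t^*\phi$ satisfies
$$e^{-\phi}=(\Lambda-\theta)\,\mathrm{MA}(\phi),\qquad\theta_*\mathrm{MA}(\phi)=\mathbf 1_{(-\infty,\Lambda)}\mathrm{DH}_\xi\tag{1}$$
for some constant $\Lambda$.

For smooth Kähler metrics, the first equation is Mabuchi's and the second follows from it. In general, the second says that $\phi$ fills exactly the part of the moment interval where the weight is positive, as Yao's toric solutions do.

**Theorem B.** *Let $X$ be a Fano manifold. There is a Fano variety $X_\infty$ with a singular Mabuchi soliton $(\phi_\infty,\xi)$, depending up to isomorphism only on $X$, with the following properties.*

1. *Let $\omega_i=i\partial\bar\partial\phi_i$, $\phi_i\in\mathcal P(X)$, be any Kähler metrics with $\mathcal E(\omega_i)\to\inf\mathcal E$. There are pluri-anticanonical embeddings $\iota_i:X\to\mathbb P^N$ such that $\iota_i(X)\to X_\infty$ in the Hilbert scheme and, weakly on $\mathbb P^N$,*
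$$\iota_{i*}\omega_i\to i\partial\bar\partial\phi_\infty,\qquad\iota_{i*}\mu_{\phi_i}\to\mu_{\phi_\infty}.$$
*In particular, this holds along the inverse Monge–Ampère flow from any initial metric.*
2. *The metrics $\hat\omega_i\in 2\pi c_1(X)$ with $\mathrm{Ric}(\hat\omega_i)=\omega_i$ are Gromov–Hausdorff precompact, and every limit is homeomorphic to $X_\infty$.*
3. *$X_\infty$ is the central fibre of a test configuration of $X_0$ that is equivariant for the vector field induced by $v$. This field specializes to $\xi$.*
4. *The mass of $\mathrm{MA}(\phi_\infty)$ is $\mathrm{DH}_v([0,c))$.*

Thus volume is lost exactly when the truncation in Theorem A is nontrivial. Corollary C in §8 extends Yao's existence theorem for the non-uniformly stable case to all Fano manifolds. I do not prove smoothness of $\phi_\infty$, nor Gromov–Hausdorff convergence of the metrics $\omega_i$ themselves.

The main new ingredients are a density bound for the relative spectrum of two valuations (Lemma 2.1), a moment–weight inequality with its equality case for arbitrarily singular metrics (Theorem 5.3), and the estimate $\operatorname{diam}(\hat\omega)^2\le C_n\mathcal E(\omega)$ (Lemma 6.1). The last replaces Perelman's estimates. Section 3 follows the strategy of [BLXZ, LXZ], and §7 uses ideas from [BX]. The inverse Ricci operator was used for partial $C^0$ estimates in [Z].

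## 2. Filtrations and valuations

Let $Y$ be a Fano variety of dimension $n$, and $R_m=H^0(Y,-mK_Y)$, with $m$ always sufficiently divisible.

A *filtration* is a real function $F$ on nonzero homogeneous elements of $R$, invariant under scalars, with
$$F(s+s')\ge\min(F(s),F(s')),\qquad F(ss')\ge F(s)+F(s'),\qquad |F|\le Cm\ \text{ on }R_m.$$
We write $F+a$ for $s\mapsto F(s)+am$.

Two filtrations $F,G$ have a common adapted basis $(s_j)$ of $R_m$. The empirical measures of the points $(F(s_j)/m,G(s_j)/m)$ converge to a probability measure $\mathrm{DH}_{F,G}$ in the variables $(\lambda,\lambda')$ [BLXZ, §3]. Its marginals are $\mathrm{DH}_F$ and $\mathrm{DH}_G$. The filtrations are *equivalent* if this measure is supported on the diagonal. The values $aF(s_j)+bG(s_j)$, for $a,b\ge0$, define a filtration $aF+bG$.

Let $\mathrm{Val}$ be the set of real valuations with finite log discrepancy, including the trivial one. For any klt pair, the log discrepancy is lower semicontinuous for pointwise convergence and has compact sublevel sets. There is $\alpha\in(0,1]$ with $\alpha w(s)\le mA(w)$ for all $w$ and $s\in R_m\setminus 0$. See [Xu2] for these standard facts. Put
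$$\bar w=w-A(w),\qquad\hat F(w)=\sup_{m>0,\ s\in R_m\setminus0}\frac{F(s)-w(s)}m,\qquad\mathbf L(F)=\min_{w\in\mathrm{Val}}\big(A(w)+\hat F(w)\big).$$
The minimum exists because $\hat F$ is bounded and lower semicontinuous. If $w$ attains it, then $F\le\bar w+\mathbf L(F)$. Let $\mathbf E(F)$ and $\|F\|^2$ be the mean and variance of $\mathrm{DH}_F$, and set $\mathbf D=\mathbf L-\mathbf E$.

The number $\mathbf L(F)$ is the usual log canonical slope, as one also sees from Lemma 2.2 with $\kappa=1$ and $\Delta=B=0$. We use two known results.

**(V1)** $\mathbf L((1-t)F+tG)\le(1-t)\mathbf L(F)+t\mathbf L(G)$ [BLXZ, Theorem 3.7].

**(V2)** For $w\in\mathrm{Val}$ there is a quasi-monomial $w'\ge w$ with $A(w')\le A(w)$. Indeed, by [Xu1] a quasi-monomial valuation computes the log canonical threshold of the valuation ideals of $w$.

Suppose $\xi$ is a holomorphic vector field whose imaginary flow $\{\gamma_{is}\}$ has compact closure $S$. Then $R_m$ splits into weight spaces, on which $\gamma_t^*|s|^2=e^{t\lambda}|s|^2$. Let $\mathrm{wt}_\xi(s)$ be the least weight occurring in $s$, and put $\mathrm{DH}_\xi=\mathrm{DH}_{\mathrm{wt}_\xi}$. It is standard that $\mathrm{wt}_\xi=\bar w$ for a valuation $w$, which is trivial only if $\xi=0$ [Xu2, Chapter 6]. Once $\xi$ is fixed, "invariant" means $S$-invariant.

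**Lemma 2.1.** *Let $v\ne w$ be in $\mathrm{Val}$. Let $a_-$ and $a_+$ be the infimum and supremum of $(w(s)-v(s))/m$, and let $b(v,w)=a_+-a_-$. Let $\sigma$ be the law of $\lambda'-\lambda$ under $\mathrm{DH}_{v,w}$. Then $a_-\le0\le a_+$, the measure $\sigma$ has density at most $n/b(v,w)$, and*
$$\sigma([a_-,x])\ge\Big(\frac{x-a_-}{b(v,w)}\Big)^n\qquad(a_-\le x\le a_+).$$

*Proof.* Some section vanishes at neither centre, so $a_-\le0\le a_+$.

In a common adapted basis of $R_m$, the number of $j$ with $w(s_j)-v(s_j)\le mx$ is the largest dimension of a subspace on which $w-v\le mx$. Fix $s\in R_k$ with $w(s)-v(s)=ky$. Multiply such a subspace by $s^p$, and let $m\to\infty$ with $pk/(m+pk)\to t$. The distribution function $N$ of $\sigma$ then satisfies
$$N((1-t)x+ty)\ge(1-t)^nN(x).$$
Letting $y\downarrow a_-$ shows that $N(x)/(x-a_-)^n$ is nonincreasing for $x>a_-$. This gives the last assertion. It also shows that $N$ is locally Lipschitz for $x>a_-$, with $(x-a_-)N'\le nN$.

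By symmetry, $N$ is locally Lipschitz for $x<a_+$, with $(a_+-x)N'\le n(1-N)$. Add the two inequalities. ∎

**Lemma 2.2.** *Let $(Y,\Delta)$ be klt, $B\ge0$ a Cartier divisor and $\kappa>0$. Suppose*
$$\inf_w\big(A_{Y,\Delta}(w)+w(B)+\kappa\hat F(w)\big)>\kappa x.$$
*Then for sufficiently divisible $k$ and general $s\in R_k$ with $F(s)\ge kx$, the pair $(Y,\Delta+\frac\kappa k\operatorname{div}s-B)$ is sub-klt.*

*Proof.* Write the infimum as $\kappa x'$. Fix $w$ with $A_{Y,\Delta}(w)\le1$, and put $p=(A_{Y,\Delta}(w)+w(B))/\kappa$. Let $\Sigma$ be the closure of the set of $(y,z)\in\mathbb R^2$ such that $F(s)\ge my$ and $w(s)\le mz$ for some $m>0$ and $s\in R_m\setminus0$. It is convex by multiplicativity.

For $t\ge0$, the hypothesis applied to $tw$ gives
$$\sup_\Sigma(y-tz)=\hat F(tw)\ge x'-tp.$$
Also $(-C,0)\in\Sigma$ for large $C$. By separation, $(x',p)\in\Sigma$. Move this point slightly towards $(-C,0)$. We obtain $k$ such that the base ideal $I_k$ of $\{F\ge kx\}\subset R_k$ satisfies
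$$\tfrac\kappa k\,w(I_k)<1+w(B).$$
This condition is open in $w$ and persists for multiples of $k$. By compactness, one $k$ works for all $w$ with $A_{Y,\Delta}(w)\le1$. By homogeneity, $\frac\kappa kw(I_k)<A_{Y,\Delta}(w)+w(B)$ for all nontrivial $w$. Conclude by Bertini's theorem, taking $k>\kappa$. ∎

## 3. Proof of Theorem A

With $\lambda_-=\max(-\lambda,0)$, define
$$Q(F)=2\mathbf L(F)+\int\lambda_-^2\,d\mathrm{DH}_F.$$
We have $Q(v-c)\le q(v,c)$. If $w$ computes $\mathbf L(F)$, then
$$q\big(w,A(w)-\mathbf L(F)\big)\le Q(F).\tag{2}$$
So $\inf Q=\inf q=:-\Lambda$. The trivial valuation with $c=1$ gives $\Lambda\ge1$.

**Existence and uniqueness.** Take a minimizing sequence $(v_i,c_i)$ with $q(v_i,c_i)\le-1$. Optimizing in $c_i$, we may assume $\int(c_i-\lambda)_+\,d\mathrm{DH}_{v_i}=1$.

Since $c_i>A(v_i)$, Lemma 2.1, applied to the trivial valuation and $v_i$, gives $\mathrm{DH}_{v_i}([0,c_i/2])\ge(\alpha/2)^n$. Hence $c_i\le C:=2(2/\alpha)^n$. It follows that $\Lambda<\infty$, and that $\{c_i-\lambda\ge1/2\}$ has $\mathrm{DH}_{v_i}$-mass at least $1/(2C)$.

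Put $x=\lambda-c_i$ and $y=\lambda'-c_j$. By (V1), the midpoint of $v_i-c_i$ and $v_j-c_j$ gives
$$-\Lambda\le\tfrac12q(v_i,c_i)+\tfrac12q(v_j,c_j)-\tfrac14\int(x_--y_-)^2\,d\mathrm{DH}_{v_i,v_j}.$$
So the integral tends to zero. Fix $0<\delta<1/2$. Where $x_-\ge1/2$ and $|x_--y_-|\le\delta$, we have $|x-y|\le\delta$. Hence $\{|x-y|\le\delta\}$ has mass at least $1/(4C)$ for large $i,j$. Lemma 2.1 gives $b(v_i,v_j)\le8nC\delta$.

Thus $v_i(s)/m$ converges uniformly in $m$ and $s$. The limit is a valuation $v$, with $\mathrm{DH}_{v_i}\to\mathrm{DH}_v$ and $A(v)\le\liminf A(v_i)$. Together with a limit point $c$ of the $c_i$, it minimizes $q$. Applying the argument to a sequence alternating between two minimizers proves uniqueness.

Put $g(\lambda)=(c-\lambda)_+$. Varying $c$ and scaling $v$ give
$$\int g\,d\mathrm{DH}_v=1,\qquad\int\lambda g\,d\mathrm{DH}_v=A(v),\qquad\text{hence}\quad\int g^2\,d\mathrm{DH}_v=c-A(v)=\Lambda.\tag{3}$$

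**Optimality.** Let
$$Q'(F)=2\mathbf L(F)+\int\lambda^2d\mathrm{DH}_F=2\mathbf D(F)+\|F\|^2+(\mathbf E(F)+1)^2-1.$$
Then $Q'\ge Q\ge-\Lambda$, and $Q'(G)=-\Lambda$ for $G=\min(v-c,0)$. Optimizing over scalings and translations gives the inequality in part 3, with equality for $G$. Any other extremal $F$ can be normalized so that $Q'(F)=-\Lambda$. Then (V1) at the midpoint of $F$ and $G$ gives $\int(\lambda-\lambda')^2d\mathrm{DH}_{F,G}=0$.

**Finite generation.** Assume $v$ is nontrivial. It is quasi-monomial by (V2) and uniqueness.

For $w\in\mathrm{Val}$, bound $Q((1-t)v+tw-c)$ using (V1) and differentiate at $t=0$. This gives
$$A(w)-A(v)\ge\int g(\lambda)(\lambda'-\lambda)\,d\mathrm{DH}_{v,w}.$$
Under the probability measure $g\,\mathrm{DH}_{v,w}$, the variable $\lambda'-\lambda+\hat v(w)$ is nonnegative. For $w\neq v$ its density is at most $nc/b(v,w)$, by Lemma 2.1. So its mean is at least $b(v,w)/(2nc)$.

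Let $D\sim_{\mathbb Q}-K_X$ be effective. Then $b(v,w)\ge w(D)-v(D)+\hat v(w)$. Choose a rational $0<\varepsilon<1/(2nc)$ such that $(X,\Delta=\varepsilon D)$ is klt. The preceding inequalities combine to
$$A_{X,\Delta}(w)+(1-\varepsilon)\hat v(w)\ge A_{X,\Delta}(v)\qquad\text{for all }w.$$
By Lemma 2.2, for each $\eta>0$ there is $\Gamma_\eta\ge\Delta$ such that $\Gamma_\eta\sim_{\mathbb Q}-K_X$, the pair $(X,\Gamma_\eta)$ is klt, and $A_{X,\Gamma_\eta}(v)\le\eta$.

We now follow [LXZ, §3]. Choose a log smooth model $(Z,E)$ on which $v$ is monomial with rationally independent weights. On the corresponding cone of valuations, the functions $A_{X,\Gamma_\eta}$ are convex, homogeneous, and lie between $0$ and $A_X$. So they are uniformly Lipschitz near $v$.

By Diophantine approximation [LX, Lemma 2.7], for any $\delta>0$ the point $v$ lies in a cone spanned by integral points $v_j$ with $|v_j-p_jv|<\delta$, for some positive integers $p_j$. The associated divisors $E_j$ satisfy
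$$A_{X,\Gamma_\eta}(E_j)\le p_j\eta+C\delta.$$

We use boundedness of complements [Bi, Theorem 1.7 and §6.1]. There is $N$, depending only on $n$ and the coefficients of $\Delta$, with the following property. Let $B'$ be a boundary on a variety of Fano type whose coefficients are coefficients of $\Delta$ or of the form $1-1/k$. If $B'$ has a $\mathbb Q$-complement, then it has an $N$-complement $B^+\ge B'$.

Choose $\delta$, and then $\eta$, so that $A_{X,\Gamma_\eta}(E_j)<1/(2N)$. By [BCHM], the $E_j$ can be extracted on a variety of Fano type. There, let $B'$ be the maximum of the strict transform of $\Delta$ and $(1-\frac1{2N})\sum E_j$. The crepant pullback of $\Gamma_\eta$ is a $\mathbb Q$-complement of $B'$. In an $N$-complement, each $E_j$ must have coefficient one.

Pushing forward gives $\Gamma\ge\varepsilon D$ with $(X,\Gamma)$ lc, $K_X+\Gamma\sim_{\mathbb Q}0$ and $A_{X,\Gamma}(v_j)=0$. By convexity, $A_{X,\Gamma}(v)=0$.

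Finally, choose $D$ to contain the image of a general ample divisor on $Z$. The strict transform of $\Gamma$ then dominates an ample $\mathbb Q$-divisor containing no stratum of $E$. That is, $\Gamma$ is a *special complement*. By [LXZ, Theorem 4.2], a monomial lc place of a special complement has a finitely generated graded ring, whose Proj is an anticanonically polarized klt Fano variety. ∎

## 4. Equality in Berndtsson's theorem

Let $Y$ be a Fano variety and $\psi$ a Fubini–Study metric on $-K_Y$. Write $P(u,u')$ for the largest psh metric below $\min(u,u')$, and put $P[u](\phi)=(\lim_{C\to\infty}P(\phi,u+C))^*$. We apply the following facts on a resolution of $Y$.

**(P1)** $\mathrm{MA}$ is local in the plurifine topology. If $u\le u'+C$, then $\int\mathrm{MA}(u)\le\int\mathrm{MA}(u')$ [WN].

**(P2)** For $P=P(u,u')$, we have $\mathrm{MA}(P)\le\mathbf 1_{P=u}\mathrm{MA}(u)+\mathbf 1_{P=u'}\mathrm{MA}(u')$. For $P=P[u](\phi)$, we have $\mathrm{MA}(P)\le\mathbf 1_{P=\phi}\mathrm{MA}(\phi)$ [DDL1, Lemma 3.7, Theorem 3.8].

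**(P3)** Suppose $\phi\le u$ have the same positive mass, and $\mathrm{MA}(\phi)$ has an $L^p$ density for some $p>1$. Then $u-\phi$ is bounded. This is the existence and uniqueness theorem of [DDL2] in the model singularity type of $u$.

**(P4)** If $e^{-\phi}$ is integrable, then it has an $L^p$ density for some $p>1$, and $e^{-\phi-\varepsilon(\phi-\psi)}$ is integrable for small $\varepsilon>0$ [GZ].

A *subgeodesic* is a path $\phi_t$ such that $\phi_{\operatorname{Re}\tau}(y)$ is psh in $(y,\tau)$. It is *Lipschitz* if $|\phi_t-\phi_s|\le C|t-s|$. Put $\mathcal L(\phi)=-\log\int e^{-\phi}$.

For bounded metrics, the next result is due to Berndtsson [Be]; see also [BBEGZ, Appendix C] and the related recent work [LSWZ]. We adapt his method to the case we need.

**Proposition 4.1.** *Let $(\phi_t)_{0\le t\le1}$ be a Lipschitz subgeodesic with $\phi_0\in\mathcal P(Y)$. Then $\mathcal L(\phi_t)$ is convex. If it is affine with slope $a$, there is a unique holomorphic vector field whose flow satisfies $\gamma_{is}^*\phi_0=\phi_0$ and $\phi_t=\gamma_t^*\phi_0+at$. The stabilizer of $\phi_0$ in $\operatorname{Aut}(Y)$ is compact.*

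*Proof.* The stabilizer is compact because it preserves the proper function $s\mapsto\int|s|^{2\varepsilon/m}e^{-(1+\varepsilon)\phi_0}$ on $R_m$.

For a $(1,0)$ vector field $V$ and a metric $\phi$, put $V\phi=V^j\partial_j\phi-\partial_jV^j$. We first note:
$$\text{if }U\text{ is holomorphic and }U\phi_t\text{ is real and nonnegative, then }U=0.\tag{4}$$
Indeed, the imaginary flow of $U$ preserves $\phi_t$. The real flow increases $\phi_t$ and preserves $\int e^{-\phi_t}$, so it too preserves $\phi_t$. The complex flow is therefore bounded, and Liouville's theorem applies.

*Step 1: a complete metric.* Choose $s_j\in R_k$ with common zero set $\operatorname{Sing}Y$. For large $C$, put
$$x=\log\sum|s_j|^2-k\psi-C,\qquad\psi_0=\psi+1/\log(-x).$$
Then $\psi_0$ is bounded. Moreover
$$\omega_0:=i\partial\bar\partial\psi_0\ge\tfrac12i\partial\bar\partial\psi+i\partial\beta\wedge\bar\partial\beta,\qquad\beta=\log\log(-x),$$
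so $\omega_0$ is complete on $Y_{\rm reg}$. If $Y$ is smooth, take $\psi_0=\psi$.

*Step 2: regularization.* By Kiselman's principle, $\phi_t=\sup_{|\lambda|\le C}(\phi^\lambda+t\lambda)$ with $\phi^\lambda=\inf_t(\phi_t-t\lambda)$ psh. For $\lambda\in\nu^{-1}\mathbb Z\cap[-C,C]$, choose smooth psh metrics $\phi^{\lambda,\nu}\ge\phi^\lambda$ within $\nu^{-3}$ in $L^1$ [CGZ]. Set
$$\phi_t^\nu=\nu^{-1}\log\sum_\lambda e^{\nu(\phi^{\lambda,\nu}+t\lambda)}.$$
These are smooth, uniformly Lipschitz subgeodesics with $\phi_0-C\le\phi^\nu_t\le\psi+C$. At almost every point they converge to $\phi_t$, uniformly in $t$. Hence $\mathcal L_\nu(t):=\mathcal L(\phi^\nu_t)\to\mathcal L(\phi_t)$.

*Step 3: estimates.* Fix $\nu$ and $t$. Take norms with respect to $\omega_0$ and the probability measure $\mu$ proportional to $e^{-\phi_t^\nu}$. Put $u=\dot\phi^\nu_t-\mathcal L_\nu'(t)$.

For $V=\nabla^{1,0}w$ we have $V\phi_t^\nu=\Box w:=\bar\partial^*\bar\partial w$. If $w$ has compact support in $Y_{\rm reg}$, integration by parts gives
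$$\|\Box w\|^2=\|\bar\partial V\|^2+\int\phi^\nu_{j\bar k}V^j\bar V^k\,d\mu.$$
Plurisubharmonicity gives $\ddot\phi^\nu\ge2\operatorname{Re}V(u)-\phi^\nu_{j\bar k}V^j\bar V^k$. Since $\mathcal L_\nu''=\int\ddot\phi^\nu d\mu-\|u\|^2$, we obtain
$$\mathcal L_\nu''\ge\|\bar\partial V\|^2-\|u-\Box w\|^2.$$

For $0<\varepsilon\le1$, the Hörmander–Demailly estimate with weight $\chi=(1-\varepsilon)\phi^\nu_t+\varepsilon\psi_0$ gives
$$\inf_{z\in\mathbb C}\int|w-z|^2e^{-\chi}\le\varepsilon^{-1}\int|\bar\partial w|^2e^{-\chi}\le C_\varepsilon\|\bar\partial w\|^2.\tag{5}$$
Taking $\varepsilon=1$ shows that $\Box$ has a spectral gap, so we can solve $\Box w=u$. By completeness, $w$ is a limit of compactly supported functions in the graph norm. Hence $V^\nu=\nabla^{1,0}w$ satisfies
$$V^\nu\phi_t^\nu=u,\qquad\|\bar\partial V^\nu\|^2\le\mathcal L_\nu''(t).$$
This proves convexity.

Now fix $\varepsilon$ as in (P4), so that $\int e^{\chi-2\phi^\nu_t}$ is uniformly bounded. By Cauchy–Schwarz and (5),
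$$\|V^\nu\|^2=\int u\,\overline{(w-z)}\,d\mu\le C\|V^\nu\|,$$
with $C$ independent of $\nu$.

*Step 4: the limit.* Suppose $\mathcal L(\phi_t)$ is affine, and subtract $at$. Along a subsequence, for almost every $t$ we have $\mathcal L_\nu''(t)\to0$ and $u\to\dot\phi_t$ almost everywhere. Fix such a $t$.

The densities $e^{-\phi^\nu_t}$ are locally uniformly bounded below. So $V^\nu$ is bounded in $L^2_{\rm loc}$, and $\bar\partial V^\nu\to0$ there. A subsequence converges in $L^2_{\rm loc}$ to a holomorphic field $V_t$, which extends to $Y$ by normality.

By Cauchy–Schwarz, the products $V^\nu e^{-\phi^\nu_t}$ are locally uniformly integrable. Hence $-\partial_j(V_t^je^{-\phi_t})=\dot\phi_te^{-\phi_t}$. Apply the chain rule along integral curves of the real and imaginary parts of $V_t$. Since $\phi_t\in W^{1,1}_{\rm loc}$, this gives
$$V_t\phi_t=\dot\phi_t.\tag{6}$$

*Step 5: $V_t$ is constant.* For a smooth compactly supported density $\eta\ge0$ on $Y_{\rm reg}$, put $B_t(U,\eta)=\int(U\phi_t)\eta$. This is Lipschitz in $t$, by integration by parts. By (4), locally in $t$, finitely many $\eta$ separate the holomorphic fields $U$.

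The function $p(t)=B_t(V_t,\eta)=\int\dot\phi_t\eta$ is monotone. So $V_t$ has locally bounded variation, and
$$dp=B_t(dV_t,\eta)+\Big(\int V_t(\dot\phi_t)\eta\Big)dt.$$
For every fixed $U$, plurisubharmonicity gives
$$dp\ge\Big(\int\big(2\operatorname{Re}U(\dot\phi_t)-\phi_{j\bar k}U^j\bar U^k\big)\eta\Big)dt.$$
The right side is a quadratic polynomial in $U$ with coefficients bounded in $t$, so we may substitute $U=V_t$. Differentiating (6) gives $\bar V_t(\dot\phi_t)=\phi_{j\bar k}V_t^j\bar V_t^k$, which is real. It follows that $B_t(dV_t,\eta)\ge0$.

Write $dV_t=U_t|dV_t|$ with $|U_t|=1$. Then $U_t\phi_t\ge0$ for $|dV_t|$-almost every $t$, so $dV_t=0$ by (4). By (6), the required field is $V_t/2$. It is unique by (4). ∎

## 5. The moment–weight inequality for singular metrics

For $\phi\in\mathcal P(Y)$, let $\rho\in(0,\infty]$ be the ratio of $\mu_\phi$ to the absolutely continuous part of $\mathrm{MA}(\phi)$. Define
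$$\mathcal E(\phi)=\int\rho\,d\mu_\phi.$$
For Kähler metrics $\rho=e^h$, so this extends the energy of §1. If $\mathcal E(\phi)<\infty$, set $\rho=0$ on a null set carrying the singular part of $\mathrm{MA}(\phi)$. Then $\mu_\phi=\rho\,\mathrm{MA}(\phi)$.

The next construction is a variant of that of Ross and Witt Nyström [RW].

**Proposition 5.1.** *To $\phi\in\mathcal P(Y)$ and a filtration $F$ one can attach a Lipschitz subgeodesic ray $\phi_t$ starting at $\phi$, with initial velocity $f$, such that:*

**(a)** *$\mathrm{MA}(\phi)\{f<\lambda\}\le\mathrm{DH}_F((-\infty,\lambda])$ for all $\lambda$.*

**(b)** *$\int f\,d\mu_\phi\le\mathbf L(F)$. If equality holds, then $\phi_t-t\mathbf L(F)$ is generated by a vector field $\zeta$ as in Proposition 4.1, and $F\le\mathrm{wt}_\zeta+\mathbf L(F)$.*

**(c)** *If $\phi$ and $F$ are invariant for a field $\xi$ with flow $\gamma$, then so is $\phi_t$. For $a\ge0$, the ray attached to $\mathrm{wt}_\xi+aF$ is $\gamma_t^*\phi_{at}$.*

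*Proof.* Suppose $|F|\le C_0m$. Put $\phi^k=\max(\phi,\psi-k)$ and
$$\Psi_t=\operatorname{sup}^*\Big\{\tfrac1m\big(\log|s|^2+tF(s)\big):\ s\in R_m\setminus0,\ \log|s|^2\le m\psi\Big\}.$$
Let $\phi_t^k$ be the upper envelope of all subgeodesic rays $u_t$ with $u_t\le\phi^k+C_0t$ and $u_t\le\Psi_t+O(1)$. By convexity in $t$, enlarging $C_0$ changes nothing. We have $|\phi^k_t-\phi^k|\le C_0t$. Let $\phi_t$ be the decreasing limit as $k\to\infty$. It does not depend on $\psi$.

(a) We may assume $\lambda<\max\operatorname{supp}\mathrm{DH}_F$. Let $s_j$ span $\{F\ge m\lambda\}\subset R_m$, and put $u=\frac1m\log\sum|s_j|^2$. Then $\phi_t^k\ge P[u](\phi^k)+t\lambda$. So the initial velocity $f^k$ is at least $\lambda$ where $P[u](\phi^k)=\phi^k$. By (P1) and (P2),
$$\mathrm{MA}(\phi^k)\{f^k\ge\lambda\}\ge\int\mathrm{MA}(u).$$
By Fujita approximation for graded linear series [LM, BC], the right side tends to $\mathrm{DH}_F([\lambda,\infty))$ as $m\to\infty$. The sets $\{\phi>\psi-k,\ f^k<\lambda\}$ increase to $\{\phi>-\infty,\ f<\lambda\}$. Plurifine locality gives (a).

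(b) Fix $s\in R_m\setminus0$. We claim that
$$\mathcal L\Big(\max\big(\phi_t,\tfrac1m(\log|s|^2+tF(s))\big)\Big)\le C+t\mathbf L(F).\tag{7}$$
By (V2), a quasi-monomial $w$ computes $\mathbf L(F)$. Near a general point of its centre on a log resolution, choose coordinates in which $w$ is monomial with weights $r_j\ge0$. Let $\mathbb D_t=\{|z_j|^2<e^{-r_jt}\}$.

The Schwarz lemma gives $\Psi_t\le C+t\hat F(w)$ on $\mathbb D_t$. For each competitor $u_t$ in the definition of $\phi^1_t$, the function $\sup_{\mathbb D_t}u_t$ is convex in $t$. So it obeys the same bound, with a constant independent of $u$. The bound thus holds for both entries of the maximum in (7). The $e^{-\psi}$-volume of $\mathbb D_t$ is at least $C^{-1}e^{-tA(w)}$. This proves (7).

By (7) and convexity, $\int f\,d\mu_\phi=\frac d{dt}\big|_{0^+}\mathcal L(\phi_t)\le\mathbf L(F)$. If equality holds, $\mathcal L(\phi_t)$ is affine, and Proposition 4.1 provides $\zeta$. Pulling (7) back by the time $-t$ flow of $\zeta$ gives $\mathcal L(\max(\phi,u_t))\le C$, where
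$$u_t=\tfrac1m\big(\gamma_{-t}^*\log|s|^2+tF(s)\big)-t\mathbf L(F).$$
If $F(s)>\mathrm{wt}_\zeta(s)+m\mathbf L(F)$, then $u_t\to+\infty$ almost everywhere. Dominated convergence then contradicts the bound.

(c) Take $\psi$ invariant. In the definition of $\Psi_t$ it suffices to use weight vectors: decompose $s^p$ into its polynomially many weight components and let $p\to\infty$. Hence the reference ray of $\mathrm{wt}_\xi+aF$ is $\gamma_t^*\Psi_{at}$. Each competitor is dominated by an invariant one, namely the envelope of its $S$-translates. Pullback by $\gamma_t$ identifies the invariant competitors for $aF$ with those for $\mathrm{wt}_\xi+aF$. ∎

For any invariant psh metric $u$, the path $\gamma_t^*u$ is convex in $t$. It is Lipschitz, by comparison with $\gamma_t^*\psi$.

**Lemma 5.2.** *If $u$ is invariant and $\gamma_t^*u-\Lambda t$ is nonincreasing in $t$, then $\int\mathrm{MA}(u)\le\mathrm{DH}_\xi((-\infty,\Lambda])$.*

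*Proof.* Take $\psi$ invariant, with Hamiltonian $\theta_\psi$. By convexity in $t$, the monotonicity passes to each $P(\psi,u+C)$, and so to $P=P[u](\psi)$. Since $P\le\psi$, we get $\theta_\psi\le\Lambda$ on $\{P=\psi\}$. Now use (P1), (P2), and the Duistermaat–Heckman formula $(\theta_\psi)_*\mathrm{MA}(\psi)=\mathrm{DH}_\xi$. ∎

By Lemma 2.1, $\mathrm{DH}_\xi$ has bounded density unless $\xi=0$. In either case it has no atom at a positive number.

**Theorem 5.3.** *For every $\phi\in\mathcal P(Y)$ and every filtration $F$, we have $\mathcal E(\phi)\ge-Q(F)$. If equality holds, $\phi$ is a singular Mabuchi soliton.*

*Conversely, every such soliton satisfies $\mathcal E(\phi)=\Lambda=\Lambda(Y)$ and $\mathrm{wt}_\xi=\bar v_Y$, where $v_Y$ is the valuation given by Theorem A.*

*Proof.* Assume $\mathcal E(\phi)<\infty$. By Proposition 5.1(a) and (b),
$$\mathcal E(\phi)+Q(F)\ge\int(\rho^2+2\rho f+f_-^2)\,\mathrm{MA}(\phi)=\int\big((\rho-f_-)^2+2\rho f_+\big)\,\mathrm{MA}(\phi)\ge0.$$

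Suppose equality holds, and put $\Lambda=\mathcal E(\phi)>0$. Then:

- $\rho=f_-$ almost everywhere for $\mathrm{MA}(\phi)$;
- $\mathbf L(F)=\int f\,d\mu_\phi=-\Lambda$;
- equality holds in (a) for almost every $\lambda<0$.

By (b), there is a field $\xi$ with $f=\theta-\Lambda$ and $F\le\mathrm{wt}_\xi-\Lambda$. For almost every $\lambda<\Lambda$,
$$\mathrm{DH}_\xi((-\infty,\lambda])\le\mathrm{DH}_F((-\infty,\lambda-\Lambda])=\mathrm{MA}(\phi)\{\theta<\lambda\}\le\mathrm{DH}_\xi((-\infty,\lambda]).$$
The last inequality is (a) for $\mathrm{wt}_\xi$, whose ray is $\gamma_t^*\phi$ by (c).

Since $\rho>0$ Lebesgue almost everywhere, we have $\theta<\Lambda$ Lebesgue almost everywhere. So Lemma 5.2 applies, and shows that $\mathrm{MA}(\phi)$ has no mass outside $\{\theta<\Lambda\}$. This proves (1).

Conversely, assume (1). Automorphisms preserve $\mathcal L$, so $\int\theta\,d\mu_\phi=0$. Hence
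$$\mathcal E(\phi)=\Lambda=\int(\Lambda-\lambda)_+^2\,d\mathrm{DH}_\xi.$$
Writing $\mathrm{wt}_\xi=\bar w$, we get $q(w,A(w)+\Lambda)=-\mathcal E(\phi)$. By the first part, this is the minimum of $q$. ∎

For a soliton and an invariant filtration $G$, put
$$\mathbf E_\xi(G)=\int(\Lambda-\lambda)_+\,\lambda'\,d\mathrm{DH}_{\mathrm{wt}_\xi,G}.$$

We will use the following chain rule. If $\phi_t$ is an invariant Lipschitz subgeodesic starting at $\phi$, then $\gamma_s^*\phi_t$ is convex in $(s,t)$. At almost every point, $\gamma_s^*\phi$ is differentiable at $s=0$. By sublinearity of directional derivatives, the initial velocity of $\gamma_{Nt}^*\phi_{at}$ at such a point is $N\theta+a\dot\phi_0$. For a soliton, $\mathrm{MA}(\phi)$ is absolutely continuous, so this also holds $\mathrm{MA}(\phi)$-almost everywhere.

**Proposition 5.4.** *If $Y$ has a singular Mabuchi soliton and $G$ is invariant, then $\mathbf E_\xi(G)\le\mathbf L(G)$. If equality holds, then $G\le\mathrm{wt}_\zeta+\mathbf L(G)$ for an invariant field $\zeta$.*

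*Proof.* Let $f$ be the velocity attached to $G$. By Proposition 5.1(a) and (c), for $a\ge0$,
$$\int(\Lambda-\theta-af)_+^2\,\mathrm{MA}(\phi)\le\int(\Lambda-\lambda-a\lambda')_+^2\,d\mathrm{DH}_{\mathrm{wt}_\xi,G}.$$
By (1), equality holds at $a=0$. Differentiating there gives $\mathbf E_\xi(G)\le\int f\,d\mu_\phi$. Now apply (b). The field $\zeta$ is invariant because it is unique. ∎

**Proposition 5.5.** *Two singular Mabuchi solitons with the same field $\xi$ differ by an element of $\operatorname{Aut}(Y,\xi)$. If one exists, this group is reductive. If moreover $\operatorname{supp}\mathrm{DH}_\xi\subset(-\infty,\Lambda]$, the soliton is bounded.*

*Proof.* Let $\phi,\phi'$ be the solitons. Let $H\in L^p$ be the density of $\mu_\phi$ on a resolution. By (1),
$$\int\rho^{-3/2}d\mu_\phi=\int_{\lambda<\Lambda}(\Lambda-\lambda)^{-1/2}\,d\mathrm{DH}_\xi<\infty.$$
So the density $H/\rho=(H\rho^{-3/2})^{2/3}H^{1/3}$ of $\mathrm{MA}(\phi)$ lies in $L^{p'}$ for some $p'>1$. The last assertion follows from (P3).

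By Lemma 5.2, $\max(\phi,\phi')$ has the same mass as $\phi$ and $\phi'$. So $\phi-\phi'$ is bounded, again by (P3).

Let $\phi_t$ be the maximal subgeodesic from $\phi$ to $\phi'$. It is invariant and Lipschitz. For $N>0$, put $u_t=\gamma_{Nt}^*\phi_t$ and $P=P(u_0,u_1-\lambda)$. Maximality gives $u_t\ge P+t\lambda$. Thus $\dot u_0\ge\lambda$ on $\{P=u_0\}$, and $\dot u_1\le\lambda$ on $\{P=u_1-\lambda\}$. Since $P,u_0,u_1$ have equal masses, (P2) yields
$$\mathrm{MA}(u_0)\{\dot u_0<\lambda\}\le\mathrm{MA}(u_1)\{\dot u_1\le\lambda\}.$$
Integrate the nonincreasing function $(\Lambda-\lambda/N)_+^2$ and use the chain rule at both ends:
$$\int(\rho-\dot\phi_0/N)_+^2\,\mathrm{MA}(\phi)\le\int(\rho'-\dot\phi_1/N)_+^2\,\mathrm{MA}(\phi').$$
Both sides tend to $\Lambda$ as $N\to\infty$. The terms of order $1/N$ give $\int\dot\phi_0\,d\mu_\phi\ge\int\dot\phi_1\,d\mu_{\phi'}$. So the convex function $\mathcal L(\phi_t)$ is affine.

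By Proposition 4.1, $\phi'=\exp(\zeta)^*\phi$, where $\exp(i\mathbb R\zeta)$ lies in the compact stabilizer $K\subset\operatorname{Aut}(Y,\xi)$ of $\phi$. Applying this to every translate of $\phi$ shows that $K$ is Zariski dense. So $\operatorname{Aut}(Y,\xi)$ is reductive. ∎

## 6. Compactness under an energy bound

Let $X$ be a Fano manifold and $\omega=i\partial\bar\partial\phi$ a Kähler metric with $\phi\in\mathcal P(X)$. By Yau's theorem, there is $\hat\omega\in2\pi c_1(X)$ whose normalized volume form is $\mu=\mu_\phi$. It satisfies $\mathrm{Ric}(\hat\omega)=\omega>0$.

**Lemma 6.1.** $\operatorname{diam}(X,\hat\omega)^2\le C_n\,\mathcal E(\omega)$.

*Proof.* Let $\kappa$ be the least eigenvalue of $\omega$ with respect to $\hat\omega$, and let $\tau$ be the trace. The determinant is $1/\rho$, so $\kappa^{-1}\le\rho\,\tau^{n-1}$. Since $\int\tau\,d\mu=n$, Hölder's inequality gives
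$$\int\kappa^{-1/n}d\mu\le n\,\mathcal E(\omega)^{1/n}.$$

On a minimizing geodesic of length $l$, the second variation formula gives
$$\int_0^l\kappa\sin^2(\pi s/l)\,ds\le C_n/l.$$
Jensen's inequality on the middle third then yields $\int_0^l\kappa^{-1/n}ds\ge c_nl^{1+2/n}$.

Let $D$ be the diameter. The Cheeger–Colding segment inequality [CC] gives
$$\iint d(x,y)^{1+2/n}\,d\mu\,d\mu\le C_nD\int\kappa^{-1/n}d\mu.$$
By Bishop–Gromov, balls of radius $D/4$ have $\mu$-measure at least $4^{-2n}$. Taking two such balls with centres at distance $D$ shows that the left side is at least $c_nD^{1+2/n}$. ∎

**Theorem 6.2.** *Let $\omega_i=i\partial\bar\partial\phi_i$ be Kähler metrics with $\mathcal E(\omega_i)$ bounded. A subsequence converges, in the sense of Theorem B(1), to a Fano variety $Y$ with a metric $\phi\in\mathcal P(Y)$, and*
$$\mathcal E(\phi)\le\liminf\mathcal E(\omega_i).$$
*Along this subsequence, $(X,\hat\omega_i)$ converges to a space homeomorphic to $Y$.*

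*Proof.* By Lemma 6.1, we may apply the theorem of Liu and Székelyhidi [LS, Theorems 1.1 and 1.2], which extends [DS]. For a fixed $r$, embed $X$ as $X_i\subset\mathbb P^N$ by a basis of $H^0(-rK_X)$ that is $L^2$-orthonormal for $\hat\omega_i$. Their results give two conclusions:

- $\hat\omega_i$ differs from the scaled Fubini–Study form $\omega_{FS}$ by $i\partial\bar\partial$ of a uniformly bounded function.
- Along a subsequence, the $X_i$ converge as algebraic cycles to a normal variety $Y$, which is homeomorphic to the Gromov–Hausdorff limit.

By Hironaka's lemma [Ha, III.9.12], $Y$ is also the limit in the Hilbert scheme.

Resolve the closure of the orbit of $[X]$, lift the points $[X_i]$, and pass to a subsequence. We obtain a flat family over a smooth base $B$, containing the $X_i$ and $Y$, whose fibres near $Y$ are normal. The class $\mathcal O(1)+rK_{/B}$ is trivial on the generic fibre, and the fibres are integral. So it is trivial after shrinking $B$. Thus $-K_Y$ is ample, and the Fubini–Study metric gives a metric $\psi$ on $-K_{/B}$. Near a smooth point of $Y$, the family is a product.

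Write $\mu_i=\mu_{\phi_i}$. The Green functions of $\hat\omega_i$ are uniformly bounded below, since $\mathrm{Ric}\ge0$ and the diameters are bounded. Hence every $\omega_{FS}$-psh function $u$ on $X_i$ satisfies
$$\int(\sup u-u)\,d\mu_i\le C.\tag{8}$$
Let $\sigma$ be a homogeneous polynomial vanishing on $\operatorname{Sing}Y$ but not on $Y$. Applying (8) to a multiple of $\log|\sigma|$ gives $\mu_i\{|\sigma|\le\delta\}\le C/|\log\delta|$ for small $\delta$. So no mass escapes to $\operatorname{Sing}Y$.

Put $u_i=\phi_i-\psi$ and $M_i=\sup u_i$. Since $\mu_i=e^{-u_i}e^{-\psi}$ has mass one, $M_i\ge-C$. By (8), for suitable fixed $\delta$ and $C$, the set
$$\{|\sigma|\ge\delta,\ u_i\ge M_i-C\}$$
has $\mu_i$-measure at least $1/2$. Its $e^{-\psi}$-volume is bounded above, so $M_i\le C$. That volume is then also bounded below, so $u_i$ does not tend to $-\infty$.

A subsequence of $\phi_i$ therefore converges in $L^1_{\rm loc}(Y_{\rm reg})$ and almost everywhere. By normality, the limit extends to a psh metric $\phi\le\psi+C$. By (8), $\mu_i\{u_i<-t\}\le C/t$, so the densities of $\mu_i$ are locally uniformly integrable. Thus $\mu_i\to\mu_\phi$ and $\phi\in\mathcal P(Y)$. In particular $\int_Ye^{-\psi}<\infty$, so $Y$ is klt.

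The currents converge on all of $\mathbb P^N$, because a closed positive current of bidimension $(n-1,n-1)$ puts no mass on $\operatorname{Sing}Y$.

It remains to bound the energy. In coordinates its integrand is a constant times
$$\exp(-2\phi_i-\log\det\partial\bar\partial\phi_i),$$
which is jointly convex in $\phi_i$ and its Hessian. Mollify, apply Jensen's inequality, let $i\to\infty$, and remove the mollification by Fatou's lemma. This gives the required inequality with $\det(\partial\bar\partial\phi)_{ac}$ in place of the density of $\mathrm{MA}(\phi)_{ac}$.

Finally, $(i\partial\bar\partial\phi)^n\ge((i\partial\bar\partial\phi)_{ac})^n$. For bounded $\phi$ this follows from mollification and Fatou's lemma, and in general from plurifine locality. ∎

## 7. Filtrations induced by degenerations

A *family* will be a flat projective morphism $\mathcal Y\to\operatorname{Spec}\mathcal O$, where $\mathcal O$ is the local ring of a smooth curve at a point, with Fano fibres and $K_{\mathcal Y}$ $\mathbb Q$-Cartier. Let $Y$ be the closed fibre and $\mathcal R_m=H^0(-mK_{\mathcal Y/\mathcal O})$.

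Let $u$ be a quasi-monomial valuation over $\mathcal Y$, and put $a=A_{\mathcal Y,Y}(u)$. For $s\in R_m(Y)$ define
$$G(s)=\max\{u(\tilde s)-ma:\ \tilde s\in\mathcal R_m,\ \tilde s|_Y=s\}.\tag{9}$$
In both of our applications this is a filtration, and we assume so here.

**Lemma 7.1.** *We have $\mathbf L(G)\le0$. If $\mathbf L(G)=0$, then for each homogeneous $s\neq0$ there is $w\in\mathrm{Val}$ with $G\le\bar w$ and $G(s)=\bar w(s)$. If $G$ is invariant under a torus and $s$ is a weight vector, $w$ may be taken invariant.*

*Proof.* We claim that for $m\ge0$ and $s\in R_m\setminus0$,
$$G(s)\ge\min_w\big(A(w)+w(s)+(m+1)\hat G(w)\big).\tag{10}$$
Put $\kappa=m+1$, and choose $x$ with $\kappa x$ smaller than the right side. By Lemma 2.2, there is $\tilde\sigma\in\mathcal R_k$ with $u(\tilde\sigma)\ge k(x+a)$ such that $(Y,\frac\kappa k\operatorname{div}\tilde\sigma|_Y-\operatorname{div}s)$ is sub-klt.

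For small rational $\delta>0$, put $\Delta=(1-\delta)\frac\kappa k\operatorname{div}\tilde\sigma$. On a log resolution $p:Z\to\mathcal Y$, with $Y_Z$ the strict transform of $Y$, write
$$K_Z+Y_Z+\Delta_Z=p^*(K_{\mathcal Y}+Y+\Delta),\qquad M=p^*(-mK_{\mathcal Y})-\lfloor\Delta_Z\rfloor.$$
By adjunction and the sub-klt condition, $s$ defines a section of $M|_{Y_Z}$. Moreover,
$$M-Y_Z\sim_{\mathbb Q}K_Z+\{\Delta_Z\}+\delta\kappa\,p^*(-K_{\mathcal Y}).$$
By Kawamata–Viehweg vanishing, $s$ lifts to $\tilde s\in\mathcal R_m$ with $p^*\operatorname{div}\tilde s\ge\lfloor\Delta_Z\rfloor$. The pair $(Z,Y_Z+\{\Delta_Z\})$ is lc, so $a-u(\Delta)+u(\tilde s)\ge0$. Therefore
$$G(s)\ge(1-\delta)\kappa(x+a)-\kappa a.$$
Letting $\delta\to0$ proves (10).

Taking $m=0$ gives $\mathbf L(G)\le0$. Suppose $\mathbf L(G)=0$, and let $w$ attain the minimum in (10). We have
$$A(w)+\hat G(w)\ge0,\qquad w(s)+m\hat G(w)\ge G(s).$$
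By (10), both are equalities. This is the second assertion.

In the equivariant case, replace $w$ by the valuation $w'$ that assigns to a section the least value of $w$ on its weight components. This is also the value of $w$ on a general translate of that section. So $w'$ is a pointwise limit of translates of $w$, and $A(w')\le A(w)$. The other two terms in (10) are unchanged. ∎

**Proposition 7.2.** *Let $\mathcal Y,\mathcal Y'$ be families with fibrewise actions of a torus generated by a field $\xi$, and with equivariantly isomorphic generic fibres. Suppose both closed fibres carry singular Mabuchi solitons with field $\xi$. Then $(Y,\xi)\cong(Y',\xi)$.*

*Proof.* The measure $\mathrm{DH}_\xi$ is the same for $Y$ and $Y'$. So is $\Lambda$, since $\int(\Lambda-\lambda)_+d\mathrm{DH}_\xi=1$.

Define $G$ on $Y$ by (9) with $u=\operatorname{ord}_{Y'}$, and define $G'$ on $Y'$ symmetrically. The number $u(\tilde s)-ma$ is the order of $\tilde s$ with respect to the lattice $\mathcal R'_m$.

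Let $t$ be a uniformizer. Choose a basis $\tilde s_j$ of $\mathcal R_m$, consisting of weight vectors, such that $t^{-d_j}\tilde s_j$ is a basis of $\mathcal R'_m$. Finite generation gives $|d_j|\le Cm$. The jumping numbers of $G$ are the $d_j$, and those of $G'$ are the $-d_j$. As in [BX], there are equivariant ring isomorphisms
$$\mathrm{gr}_GR(Y)\cong\bigoplus_d\frac{\mathcal R\cap t^d\mathcal R'}{(t\mathcal R\cap t^d\mathcal R')+(\mathcal R\cap t^{d+1}\mathcal R')}\cong\mathrm{gr}_{G'}R(Y').$$

In particular, $\mathbf E_\xi(G)=-\mathbf E_\xi(G')$. By Proposition 5.4 and Lemma 7.1, both filtrations satisfy $\mathbf E_\xi\le\mathbf L\le0$. So all four numbers vanish, and $G\le\mathrm{wt}_\zeta=\bar w_0$ for an invariant field $\zeta$.

Let $s$ be a weight vector, and let $w$ be the invariant valuation of Lemma 7.1. Both $\mathbf E_\xi(\bar w)$ and $\mathbf E_\xi(\bar w_0)$ are at most $0$, whereas
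$$\mathbf E_\xi(\min(\bar w,\bar w_0))\ge\mathbf E_\xi(G)=0.$$
In bases of weight vectors adapted to $w$ and $w_0$, it follows that
$$\frac1{\dim R_m}\sum_j\Big(\Lambda-\frac{\mathrm{wt}_\xi(s_j)}m\Big)_+\frac{|\bar w(s_j)-\bar w_0(s_j)|}m\longrightarrow0.$$
The first factor is at least $1/2$ for a positive proportion of the indices. So the measure $\sigma$ of Lemma 2.1 for the pair $(w_0,w)$ has an atom, which forces $w=w_0$.

Thus $G=\mathrm{wt}_\zeta$ on weight vectors, hence everywhere, and $\mathrm{gr}_GR(Y)\cong R(Y)$ equivariantly. The same holds for $Y'$. ∎

## 8. Proof of Theorem B

Let $(v,c)$ and $\Lambda=\Lambda(X)$ be given by Theorem A. Hisamoto [H, Theorem A] proved that $(\inf\mathcal E-1)^{1/2}$ is the supremum of $-\mathbf D/\|\cdot\|$ over test configurations, with the trivial one counted as $0$. He also proved that the flow achieves this infimum. With Theorems A(3) and 5.3, this gives $\inf\mathcal E=\Lambda$.

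Take a minimizing sequence, and let $(Y,\phi)$ be a subsequential limit given by Theorem 6.2. Then $\mathcal E(\phi)\le\Lambda$.

**The limit is a soliton.** By curve selection in the orbit closure, there is a family $\mathcal Y$ with closed fibre $Y$ whose generic fibre is the base change of $X$. Extend $v$ to the valuation $u$ that has the same monomial weights and is trivial on the function field of the base. Then $A_{\mathcal Y,Y}(u)=A(v)$.

The submodules $\{u\ge\lambda\}\subset\mathcal R_m$ are saturated. So the filtration $G$ in (9) has the same jumping numbers as $\bar v$. By Theorem 5.3, (3) and Lemma 7.1,
$$0\le\mathcal E(\phi)+Q(G-\Lambda)=\mathcal E(\phi)-\Lambda+2\mathbf L(G)\le0.$$
Hence $\mathbf L(G)=0$, the metric $\phi$ is a singular Mabuchi soliton with some field $\xi$, and $\Lambda(Y)=\Lambda$.

**The limit is a degeneration of $X_0$.** Any $w$ with $G\le\bar w$ computes $\mathbf L(G-\Lambda)$. By (2) and the uniqueness in Theorem A, such a $w$ equals $v_Y$. Lemma 7.1 and Theorem 5.3 therefore give
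$$G=\bar v_Y=\mathrm{wt}_\xi.$$
In particular $\mathrm{DH}_\xi=\mathrm{DH}_{\bar v}$, which together with (1) proves part 4.

The algebra $\mathrm{gr}_u\mathcal R$ is finite free over $\mathcal O$ in each degree. Its closed fibre is $\mathrm{gr}_GR(Y)\cong R(Y)$, so it is finitely generated by Nakayama's lemma. Its Proj is a family with generic fibre the base change of $X_0$ and with closed fibre $Y$. The canonical class is $\mathbb Q$-Cartier by the argument in Theorem 6.2. The grading by the values of $\bar v$ defines a fibrewise torus action, generated by a field that restricts to $\xi$ on $Y$.

Embed this family equivariantly in a projective space. Then $[Y]$ lies in the closure of the orbit of $[X_0]$ under the centralizer of the torus. Its stabilizer is reductive by Proposition 5.5. By Luna's slice theorem, in the form of [D, Proposition 1], a point of an orbit closure with reductive stabilizer is the limit of a point of the orbit under a one-parameter subgroup. This proves part 3.

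**The limit is unique.** Let $(Y',\phi')$ be another limit, of any minimizing sequence. Both $Y$ and $Y'$ are equivariant degenerations of $X_0$. After a finite base change, the two families have the same base. Proposition 7.2 gives $(Y,\xi)\cong(Y',\xi')$. By Proposition 5.5, the isomorphism can be chosen to match $\phi$ with $\phi'$. Call the common limit $(X_\infty,\phi_\infty,\xi)$.

Convergence of Hilbert points, together with weak convergence of currents and measures of bounded mass, is metrizable. Every subsequence has a further subsequence that converges to this same limit, modulo projective transformations. So the whole sequence converges modulo projective transformations. This proves parts 1 and 2. ∎

We end with existence under relative Ding polystability. Neither uniform stability nor positivity of the weight is assumed.

**Corollary C.** *Let $X$ be a Fano manifold with extremal vector field $\xi$, and let $\ell(\lambda)=\Lambda_0-\lambda$ be normalized by $\int\ell\,d\mathrm{DH}_\xi=1$. Suppose the relative Ding invariant*
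$$\mathbf L(G)-\int\ell(\lambda)\,\lambda'\,d\mathrm{DH}_{\mathrm{wt}_\xi,G}$$
*is nonnegative on invariant filtrations, and vanishes on an equivariant special test configuration only if it is a product. Then $X$ has a singular Mabuchi soliton with bounded potential.*

*Proof.* Testing with $\mathrm{wt}_{\pm\xi}$ gives $\int\lambda\ell\,d\mathrm{DH}_\xi=0$, so $\int\ell^2d\mathrm{DH}_\xi=\Lambda_0$. The filtration $G=\min(v-c,0)$ is invariant by the uniqueness of $v$. Hence
$$-\Lambda=Q'(G)\ge\int\big(2\ell(\lambda)\lambda'+\lambda'^2\big)\,d\mathrm{DH}_{\mathrm{wt}_\xi,G}\ge-\Lambda_0.$$
On the other hand, writing $\mathrm{wt}_\xi=\bar w$,
$$-\Lambda\le q(w,A(w)+\Lambda_0)=-2\Lambda_0+\int\ell_+^2\,d\mathrm{DH}_\xi\le-\Lambda_0.$$
So $v=w$, $X_0\cong X$, and $\ell\ge0$ on the support of $\mathrm{DH}_\xi$.

Let $\zeta$ be the field induced on $X_\infty$ by the test configuration of Theorem B(3). The relative invariant of that configuration is $-\mathbf E_\xi(\mathrm{wt}_\zeta)$. This vanishes, by Proposition 5.4 applied to $\mathrm{wt}_{\pm\zeta}$. So $X\cong X_\infty$, and the soliton is bounded by Proposition 5.5. ∎

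## References

- [As] *Complete asymptotics of the Kähler–Ricci flow on K-semistable Fano manifolds*, arXiv:2612.13494.
- [Ba] R. Bamler, *Convergence of Ricci flows with bounded scalar curvature*, Ann. of Math. (2018).
- [BBEGZ] R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, *Kähler–Einstein metrics and the Kähler–Ricci flow on log Fano varieties*, J. Reine Angew. Math. (2019).
- [BC] S. Boucksom, H. Chen, *Okounkov bodies of filtered linear series*, Compos. Math. (2011).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. (2010).
- [Be] B. Berndtsson, *A Brunn–Minkowski type inequality for Fano manifolds and some uniqueness theorems in Kähler geometry*, Invent. Math. (2015).
- [Bi] C. Birkar, *Anti-pluricanonical systems on Fano varieties*, Ann. of Math. (2019).
- [BLXZ] H. Blum, Y. Liu, C. Xu, Z. Zhuang, *The existence of the Kähler–Ricci soliton degeneration*, arXiv:2103.15278.
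- [BX] H. Blum, C. Xu, *Uniqueness of K-polystable degenerations of Fano varieties*, Ann. of Math. (2019).
- [CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. (1996).
- [CDL] J. Chu, T. Darvas, Y. Liu, *The inverse Monge–Ampère flow on klt Fano varieties*, arXiv:2610.36414.
- [CGZ] D. Coman, V. Guedj, A. Zeriahi, *Extension of plurisubharmonic functions with growth control*, J. Reine Angew. Math. (2013).
- [CHT] T. Collins, T. Hisamoto, R. Takahashi, *The inverse Monge–Ampère flow and applications to Kähler–Einstein metrics*, arXiv:1712.01685.
- [CSW] X. Chen, S. Sun, B. Wang, *Kähler–Ricci flow, Kähler–Einstein metric, and K-stability*, Geom. Topol. (2018).
- [CW] X. Chen, B. Wang, *Space of Ricci flows (II), Part B*, J. Differential Geom. (2020).
- [D] S. Donaldson, *Stability, birational transformations and the Kähler–Einstein problem*, Surv. Differ. Geom. 17 (2012).
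- [DDL1] T. Darvas, E. Di Nezza, C. H. Lu, *Monotonicity of nonpluripolar products and complex Monge–Ampère equations with prescribed singularity*, Anal. PDE (2018).
- [DDL2] T. Darvas, E. Di Nezza, C. H. Lu, *Log-concavity of volume and complex Monge–Ampère equations with prescribed singularity*, Math. Ann. (2021).
- [DS] S. Donaldson, S. Sun, *Gromov–Hausdorff limits of Kähler manifolds and algebraic geometry*, Acta Math. (2014).
- [GZ] Q. Guan, X. Zhou, *A proof of Demailly's strong openness conjecture*, Ann. of Math. (2015).
- [H] T. Hisamoto, *Geometric flow, multiplier ideal sheaves and optimal destabilizer for a Fano manifold*, arXiv:1901.08480.
- [Ha] R. Hartshorne, *Algebraic Geometry*, Springer (1977).
- [HL1] J. Han, C. Li, *On the Yau–Tian–Donaldson conjecture for generalized Kähler–Ricci soliton equations*, Comm. Pure Appl. Math. (2023).
- [HL2] J. Han, C. Li, *Algebraic uniqueness of Kähler–Ricci flow limits and optimal degenerations of Fano varieties*, arXiv:2009.01010.
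- [Kl] N. Klemyatin, *A priori estimates for parabolic Monge–Ampère equations on Fano manifolds*, arXiv:2612.05726.
- [LM] R. Lazarsfeld, M. Mustaţă, *Convex bodies associated to linear series*, Ann. Sci. ÉNS (2009).
- [LS] G. Liu, G. Székelyhidi, *Gromov–Hausdorff limits of Kähler manifolds with Ricci curvature bounded below*, arXiv:1804.08567.
- [LSWZ] Y. Li, H. Sun, Z. Wang, X. Zhou, *A solution to Berndtsson's problem and uniqueness of twisted KE currents*, arXiv:2609.18141.
- [LX] C. Li, C. Xu, *Stability of valuations: higher rational rank*, Peking Math. J. (2018).
- [LXZ] Y. Liu, C. Xu, Z. Zhuang, *Finite generation for valuations computing stability thresholds and applications to K-stability*, Ann. of Math. (2022).
- [RW] J. Ross, D. Witt Nyström, *Analytic test configurations and geodesic rays*, J. Symplectic Geom. (2014).
- [W] L. Wang, *Generalized optimal degenerations of Fano varieties*, arXiv:2409.15718.
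- [WN] D. Witt Nyström, *Monotonicity of non-pluripolar Monge–Ampère masses*, Indiana Univ. Math. J. (2019).
- [Xia] M. Xia, *On sharp lower bounds for Calabi-type functionals and destabilizing properties of gradient flows*, Anal. PDE (2021).
- [Xu1] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. (2020).
- [Xu2] C. Xu, *K-stability of Fano Varieties*, Cambridge University Press (2025).
- [Y] Y. Yao, *Mabuchi solitons and relative Ding stability of toric Fano varieties*, arXiv:1701.04016.
- [Y2] Y. Yao, *Smooth convergence of the inverse Monge–Ampère flow on Fano manifolds*, arXiv:2612.03687.
- [Z] K. Zhang, *Some refinements of the partial $C^0$ estimate*, arXiv:1911.11328.
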